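# Automorphisms of free groups keep their growth in free Burnside groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\varphi$ be an automorphism of a free group, and let $g$ be a conjugacy class that grows exponentially under $\varphi$. We prove that the length of $\varphi^k(g)$ in the free Burnside group of exponent $n$, divided by its length in the free group, tends to $1$ as $n\to\infty$, uniformly in $k$. There is no parity or divisibility condition on $n$. Consequently an outer automorphism keeps its exponential growth rate in all free Burnside groups of large exponent. This strengthens a theorem of Coulon and Hilion and answers two of their questions.

## 1. Introduction

Let $F$ be a free group with a fixed basis of size $r\ge2$. Let $F^n$ be the subgroup generated by all $n$-th powers, and let $B_r(n)=F/F^n$. For $g\in F$, write $|g|$ for its word length and $\|g\|$ for the least length of a conjugate. Write $|g|_n$ and $\|g\|_n$ for the same quantities computed in $B_r(n)$. Each $\Phi\in\mathrm{Out}(F)$ induces an element $\Phi_n\in\mathrm{Out}(B_r(n))$.

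Levitt [12, Theorem 3] proved that for $\varphi\in\mathrm{Aut}(F)$ and $g\ne1$, each of the sequences $\|\varphi^k(g)\|$ and $|\varphi^k(g)|$ is within a bounded ratio of some sequence $k^\delta\lambda^k$, where $\lambda\ge1$ and $\delta\in\mathbb N$. The pair $(\lambda,\delta)$ is the *growth type*. The growth is *exponential* if $\lambda>1$ and *polynomial* otherwise. For a given $\varphi$, conjugacy classes have only finitely many exponential growth types [12, Theorem 6.2]. The *exponential growth rate* of an outer automorphism $\Psi$ of a finitely generated group is
$$\mathrm{EGR}(\Psi)=\sup_g\ \limsup_{k\to\infty}\|\Psi^k(g)\|^{1/k}.$$

### Previous results

Cherepanov [2] gave the first automorphisms of $B_r(n)$ of infinite order. Coulon [4] proved that $\Phi_n$ has infinite order for large odd $n$ when $\Phi$ is hyperbolic. He also proved that $\Phi_n$ has finite order for every $n$ when $\Phi$ grows polynomially. The best general result that I know is the following.

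**Theorem (Coulon–Hilion [8]).** *If $\Phi$ grows exponentially, there are $\kappa$ and $n_0$ such that $\Phi_{\kappa n}$ has infinite order for all odd $n\ge n_0$.*

Even after passing to multiples, these exponents include no power of $2$, and no prime unless $\kappa=1$. Coulon [6, Introduction] remarks that his methods could be used to extend this work to even exponents, but does not carry this out.

In the last section of [8], Coulon and Hilion ask whether $B_r(n)$ has any automorphism of exponential growth. They also ask whether, for exponentially growing $\Phi$ and large $n$, the automorphism $\Phi_n$ grows exponentially with $\mathrm{EGR}(\Phi_n)=\mathrm{EGR}(\Phi)$. I know of no earlier answer to either question.

### New results

**Theorem A.** *Let $\varphi\in\mathrm{Aut}(F)$ and $g\in F$, and suppose that $\|\varphi^k(g)\|$ grows exponentially. For every $\varepsilon>0$ there is $n_0$ such that*
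$$(1-\varepsilon)\,\|\varphi^k(g)\|\ \le\ \|\varphi^k(g)\|_n\ \le\ \|\varphi^k(g)\|$$
*for all integers $n\ge n_0$ and all $k\ge0$. The same statement holds with $|\cdot|$ in place of $\|\cdot\|$ throughout.*

**Corollary B.** *For every $\Phi\in\mathrm{Out}(F)$ there is $n_0$ such that the following hold for every integer $n\ge n_0$.*

1. *Every exponential growth type of a conjugacy class under $\Phi$ is the growth type of a conjugacy class of $B_r(n)$ under $\Phi_n$.*
2. $\mathrm{EGR}(\Phi_n)=\mathrm{EGR}(\Phi)$.
3. *If $\Phi$ grows exponentially, then $\Phi_n$ has infinite order. Moreover $\langle\Phi_n\rangle$ is undistorted in every finitely generated subgroup of $\mathrm{Out}(B_r(n))$ containing it.*

Part 3 removes both $\kappa$ and the parity condition from the Coulon–Hilion theorem. Part 2 answers their two questions. Their characterization of exponential growth also holds for each conjugacy class separately.

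**Corollary C.** *For $\Phi\in\mathrm{Out}(F)$ and a conjugacy class $g$ of $F$, the following are equivalent:*

1. *$g$ grows exponentially under $\Phi$;*
2. *the $\Phi_n$-orbit of its image is infinite for some $n$;*
3. *this orbit is infinite for all sufficiently large $n$.*

One cannot take $\varepsilon=0$ in Theorem A. For the automorphism $\psi:a\mapsto a,\ b\mapsto ba,\ c\mapsto cbcd,\ d\mapsto c$ of [8], the positive word $\psi^{n+1}(c)$ contains $a^n$. The constant $n_0$ in Theorem A must depend on $g$, since $g$ may be an $n$-th power. In Corollary B it must depend on $\Phi$, by examples in [8]. We do not determine the growth of every conjugacy class of one fixed $B_r(n)$.

### Method

We bound the length that a path loses in the Burnside quotient, by induction over the strata of a train track map. The inductive step is Proposition 3.1: a path with no high powers relative to a subgraph loses hardly more length than its pieces in that subgraph do.

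The yellow–red decomposition comes from [8]. For odd exponents we use a variant of Coulon's elementary moves [5], derived from Ol'shanskii's diagrams [16]. For powers of $2$ we use only the non-triviality of power-free words, and we turn it into a length estimate using the homology of a covering space. Bounding length by the norm of a $1$-chain is a familiar idea for free solvable groups [15]. The pseudometric $\mu$ of Section 3 is related to the coning-off of power-free words in [7]. Lemma 4.1(c) is a desubstitution argument in the spirit of Mossé [14].

## 2. Lengths in Burnside groups

If $d$ divides $n$, then $\|g\|_d\le\|g\|_n\le\|g\|$, and likewise for $|\cdot|$.

### 2.1 Odd exponents

An *$(m,d)$-move* on a cyclically reduced word is the following operation. Write a cyclic permutation of the word, letter for letter, as $u^mz$ with $u$ nonempty. Then replace it by the cyclic reduction of $u^{m-d}z$.

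**Proposition 2.1.** *Fix $m\ge1$, and let $d$ be odd and sufficiently large. Let $w$ be a cyclically reduced word, and let $v$ be a shortest word conjugate to $w$ modulo $F^d$. Then a finite sequence of $(m,d)$-moves takes $w$ to a cyclic permutation of $v$.*

We use the graded presentation of $F/F^d$ from [16, §§18–19]. Its relators are $d$-th powers of cyclically reduced words. "Cell" means a cell of positive rank. A contiguity subdiagram $\Gamma$ of a cell $\Pi$ to a boundary section $q$ has contour $p_1q_1p_2q_2$, with $q_1$ on $\partial\Pi$ and $q_2$ on $q$. Its *degree* is $\psi=|q_1|/|\partial\Pi|$.

We take the auxiliary parameters of [16] smaller than $1/100$. Let $\varepsilon_0$ be the one called $\varepsilon$ there; it does not depend on $d$. We need the following facts from [16].

* **(O1)** The types of diagrams are well ordered, and deleting a cell lowers the type. A disc or annular diagram of least type for its boundary labels is reduced (§13). Reduced diagrams are A-maps (Lemma 19.4), so the facts below apply to them and to their subdiagrams.
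* **(O2)** Suppose that a disc diagram with at most four boundary sections, or an annular diagram with two cyclic sections, has a cell. Then some cell has contiguity subdiagrams to these sections, at most one for each, whose degrees sum to more than $0.99$ (Corollaries 16.1 and 16.2).
* **(O3)** $|p_1|,|p_2|<0.01|\partial\Pi|$ and $|q_2|>(\psi-0.02)|\partial\Pi|$ (Lemmas 15.3 and 15.4).
* **(O4)** Every contiguity subdiagram of a cell of $\Gamma$ to $q_1$ has degree less than $0.51$ (Lemmas 15.1 and 15.8).
* **(O5)** By definition (§14), $\Gamma$ is determined by two bonds, possibly equal. If both are $0$-bonds, then $|p_1|=|p_2|=0$. Any other bond contains a cell together with a contiguity subdiagram of that cell to $q$ of degree at least $\varepsilon_0$.

The two diagram arguments below are standard; compare [16, §16] and [10, §4].

*Proof of Proposition 2.1.* Take a diagram of least type for the conjugacy of $w$ and $v$. It is annular, or a disc if $v$ is empty. We induct on its type. If there are no cells, then $w$ and $v$ are conjugate in $F$ and we are done. Otherwise let $q$ be the boundary section labelled $w$.

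Every subword of a cyclic permutation of $v$ is geodesic in $F/F^d$. A contiguity subdiagram to the section labelled $v$ therefore satisfies
$$|q_2|\le |p_1|+|p_2|+(1-\psi)|\partial\Pi|.$$
By (O3), its degree is less than $0.52$. So by (O2), some cell $\Pi$ has a contiguity subdiagram $\Gamma$ to $q$ of degree at least $\varepsilon_0$. Among all such pairs, choose one for which $\Gamma$ has the fewest cells.

By (O5) and minimality, $|p_1|=|p_2|=0$. If $\Gamma$ had a cell, then (O2) and (O4) would give a cell of $\Gamma$ with a contiguity subdiagram to $q_2$ of degree greater than $0.48$. This contradicts minimality. Hence $\Gamma$ has no cells, and the reduced labels of $q_1^{-1}$ and $q_2$ coincide.

Assume $\varepsilon_0d\ge m$. Then a cyclic permutation of $w$ has the form $u^mz$, where $u^d$ is a boundary label of $\Pi$. Delete $\Pi$ and $\Gamma$, and freely reduce the boundary. This performs an $(m,d)$-move and lowers the type. ∎

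### 2.2 Powers of two

The only deep fact about even exponents that we use is the following.

**Theorem 2.2 (Lysenok [13]; see also Ivanov [11]).** *For every $m$, the following holds for all sufficiently large powers of two $d$. In a free group of any rank, a nonempty reduced word that is a product of $d$-th powers contains a subword $u^m$ with $u$ nonempty.*

Lysenok treats all $d\ge8000$ divisible by $16$. We need only the qualitative statement above.

The next lemma converts non-triviality into a lower bound for length. If $Q$ is a quotient of $F$, write $|\cdot|_Q$ for its word length and $\tau(c)=\lim_j|c^j|_Q/j$ for the stable length of $c\in Q$. The prefixes of a word include the empty word and the word itself.

**Lemma 2.3.** *Let $Q$ be a quotient of $F$, and let $w$ be a word whose image in $Q$ is $c^\nu$, with $\nu\ge1$. Let $p\ge2\nu$ and $q\ge1$ be integers. Suppose that whenever $x,y$ are prefixes of $w$ with $[xy^{-1},w]\in F^q$, the image of $xy^{-1}$ in $Q$ lies in $\langle c\rangle$. Then*
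$$\|w\|_{pq}\ge\nu\lfloor\tau(c)\rfloor .$$

*Proof.* Put $\ell=\lfloor\tau(c)\rfloor$; we may assume $\ell\ge1$. Subadditivity gives $|c^j|_Q\ge|j|\ell$. So
$$b(x)=\min_{j\in\mathbb Z}\big(|c^{-j}x|_Q+j\ell\big)$$
defines a function $Q\to\mathbb Z$. It is $1$-Lipschitz and satisfies $b(cx)=b(x)+\ell$. Let $Z$ be the circle $\mathbb R/\ell\mathbb Z$, divided into $\ell$ edges. Then $b$ induces a map $\langle c\rangle\backslash\mathrm{Cay}(Q)\to Z$ sending each edge to an edge or a vertex.

Let $H=\langle w\rangle F^q$, and let $X$ be the Schreier graph of $H\backslash F$. The word $w$ labels a loop at the vertex $H$. Let $W\subset X$ be the subgraph traversed by this loop.

If $x,y$ are prefixes of $w$ with $Hx=Hy$, then $xy^{-1}$ commutes with $w$ modulo $F^q$. By hypothesis, $Hx\mapsto\langle c\rangle x$ therefore defines a label-preserving map $W\to\langle c\rangle\backslash\mathrm{Cay}(Q)$. Under the composite $W\to Z$, the loop $w$ has degree $\nu$.

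Extend the induced map on integral $1$-chains to a linear map $P:C_1(X)\to C_1(Z)$ by sending the edges outside $W$ to $0$. The map $P$ does not increase the $\ell^1$-norm. It sends the chain of $w$ to the chain with coefficient $\nu$ on every edge of $Z$.

Now let $v$ be a word conjugate to $w$ modulo $F^{pq}$. Since $F^{pq}\subset H^p$, there is $z\in F$ with $zvz^{-1}\in wH^p$. So $v$ labels a loop at $Hz$ whose chain is congruent modulo $p$ to the chain of $w$. Its image under $P$ has $\ell$ coefficients, each congruent to $\nu$ modulo $p$. Since $p\ge2\nu$, each has absolute value at least $\nu$. Hence $|v|\ge\nu\ell$. ∎

### 2.3 Arbitrary exponents

For $n=2^tn'$ with $n'$ odd, put
$$d(n)=\max\{n',\,2^{\lfloor t/3\rfloor}\}.$$
Then $d(n)\to\infty$ as $n\to\infty$. Either $d(n)$ is an odd divisor of $n$, or it is a power of two whose cube divides $n$. Let $\rho(n)$ be the least length of a non-trivial element of $F^n$.

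**Lemma 2.4.** *We have $\rho(n)\to\infty$. For fixed $g\in F$, we have $|g|_n=|g|$ and $\|g\|_n=\|g\|$ for all large $n$.*

*Proof.* Since $\rho(n)\ge\rho(d(n))$, the first claim follows from Proposition 2.1, with $v$ empty, and Theorem 2.2. It implies the claim about $|g|_n$.

Let $w$ be a nonempty cyclically reduced word, and let $d=d(n)$. If $d$ is odd, apply Proposition 2.1 with $m>|w|$, so that no move is possible. If $d$ is a power of two, apply Lemma 2.3 with $Q=F$, $p=d$, $q=d^2$, and $c$ the primitive root of $w$. Its hypotheses hold once $d\ge2|w|$ and $\rho(d^2)>6|w|$. In both cases $\|w\|_n=|w|$. ∎

## 3. A transfer inequality

Let $G$ be a finite connected graph. Let $h$ be a homotopy equivalence from $G$ to the rose of $F$, sending vertices to the vertex. Each edge path $\gamma$ then has a *label* $h(\gamma)\in F$. Fix a base vertex $\tilde o$ of the universal cover $\tilde G$, and use $h$ to identify the deck group with $F$.

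*Paths* are reduced edge paths. *Circuits* are nonempty cyclically reduced closed edge paths, up to cyclic permutation. The number of edges of $\gamma$ is $|\gamma|$. For a path, put $L(\gamma)=|h(\gamma)|$ and $L_n(\gamma)=|h(\gamma)|_n$. For a circuit, use $\|\cdot\|$ and $\|\cdot\|_n$ instead. The *defect* of $\gamma$ is
$$D_n(\gamma)=L(\gamma)-L_n(\gamma)\ge0.$$

The orbit map $F\to\tilde G$ is a quasi-isometry. Together with bounded cancellation [3], this gives an integer $C\ge1$, depending only on $G$ and $h$, with the following properties.

* **(G1)** $L(\gamma)\le C|\gamma|$ for paths and circuits, and $|\gamma|\le CL(\gamma)$ for circuits.
* **(G2)** If a circuit $\gamma$ is the concatenation of paths $\alpha$ and $\beta$, then $L(\alpha)+L(\beta)-C\le L(\gamma)\le L(\alpha)+L(\beta)$.
* **(G3)** If $x$ is a prefix of a nonempty cyclically reduced word $w$, then $x\tilde o$ is within $C$ of the axis of $w$ in $\tilde G$, and within $C|x|$ of $\tilde o$.

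### The trees $T_d$

Let $Y\subset G$ be a subgraph containing all the vertices. Call its edges *yellow* and the other edges *red*. Deleting the red edges of a path or circuit leaves yellow paths, called its *syllables*. We allow trivial syllables between consecutive red edges and at the ends of a path.

Collapse each yellow component of $\tilde G$ to a point. This gives an $F$-tree $T$ with trivial edge stabilizers. Let $N_d$ be the normal subgroup generated by the $d$-th powers of all elements of vertex stabilizers, and put
$$Q_d=F/N_d,\qquad T_d=N_d\backslash T.$$
The graph $T_d$ is a tree, because $N_d$ is generated by elements with fixed points. The group $Q_d$ acts on it without inversions and with trivial edge stabilizers. Let $o\in T_d$ be the image of $\tilde o$.

Each vertex stabilizer $A$ of $T$ is a free factor of $F$, hence a retract. So $A\cap F^d=A^d\subset N_d$. This has two consequences.

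* The label of a yellow loop lies in $N_d$ if and only if it lies in $F^d$.
* The group $K_d=F^d/N_d$ acts freely on $T_d$.

Call a path or circuit *$d$-reduced* if it has no subpath $e\,a\,\bar e$ with $e$ a red edge, $a$ yellow and $h(a)\in F^d$. Circuits are read cyclically. By the first consequence, this says exactly that its lifts do not backtrack in $T_d$. So a $d$-reduced path lifts to a segment of $T_d$, and a $d$-reduced circuit with a red edge lifts to the axis of a hyperbolic element of $Q_d$.

Give the edges of $T_d$ length $1$. For $x,y\in T_d$, put
$$\mu(x,y)=\sup_u\frac{\operatorname{length}\big([x,y]\cap\operatorname{Axis}(u)\big)}{\text{translation length of }u},$$
where $u$ ranges over the hyperbolic elements of $Q_d$, and $\sup\emptyset=0$. Since $[x,z]\subset[x,y]\cup[y,z]$, the function $\mu$ is a $Q_d$-invariant pseudometric. It is bounded above by the tree metric, and it does not increase on passing to a subsegment.

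For a $d$-reduced path $\gamma$, let $\mu_d(\gamma)$ be the value of $\mu$ on the endpoints of a lift. For a $d$-reduced circuit, take the maximum over all ways of cutting it at a vertex to form a path.

**Proposition 3.1.** *Fix $G,h,Y$, and numbers $M\ge1$ and $\varepsilon>0$. For all sufficiently large $n$, the following holds with $d=d(n)$. If $\gamma$ is a $d$-reduced path or circuit with at least one red edge and $\mu_d(\gamma)\le M$, then*
$$D_n(\gamma)\le\varepsilon|\gamma|+\sum_aD_d(a),$$
*where $a$ runs over the syllables of $\gamma$, with multiplicity.*

*Proof.* Throughout, "large" depends only on $G,h,Y,M,\varepsilon$. We first treat a circuit $\gamma=e_1a_1\cdots e_pa_p$, with red edges $e_i$ and syllables $a_i$. Put
$$\mathcal E(\gamma)=\tfrac\varepsilon2|\gamma|+\sum_iD_d(a_i).$$
It suffices to prove
$$L_n(\gamma)\ge L(\gamma)-\mathcal E(\gamma)-M.\tag{1}$$
Indeed, $M\le\varepsilon|\gamma|/2$ for all but finitely many circuits, and by Lemma 2.4 the exceptions have defect $0$ for large $n$.

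A *variant* of $\gamma$ is a circuit $e_1a_1'\cdots e_pa_p'$, where $a_i'$ is a yellow path with the same endpoints as $a_i$ and $h(a_i')\equiv h(a_i)$ modulo $F^d$. Any such concatenation is automatically cyclically reduced and $d$-reduced. Variants lift to the same lines in $T_d$, so they have the same value of $\mu_d$. Conversely, a $d$-reduced circuit conjugate to $\gamma$ in $Q_d$ lifts to the same axis with the same period, and so is a variant of $\gamma$.

**Step 1. For large $d$, every variant $\gamma'$ satisfies $L(\gamma')\ge L(\gamma)-\mathcal E(\gamma)$.** This step does not use the bound on $\mu_d$.

Replace the syllables one at a time. By (G2), replacing $a$ by $a'\ne a$ lowers $L$ by at most $L(a)-L(a')+C$. Put $R=2C/\varepsilon$.

If $|a|\ge R$, this quantity is at most $D_d(a)+\varepsilon|a|/2$, because $L(a')\ge L_d(a)$.

If $|a|<R$, note that $h(a')h(a)^{-1}$ is a non-trivial element of $F^d$. So $L(a')\ge\rho(d)-CR$, and the quantity is at most $2CR+C-\rho(d)$. This is negative for large $d$. Summing over the syllables proves the claim.

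**Step 2. If a cyclically reduced word $w$ represents a variant $\gamma'$, then every prefix $x$ of $w$ satisfies**
$$\mu(o,xo)\le M_1:=2C+(C^2+2C)M.\tag{2}$$

By (G3), the points $\tilde o$ and $x\tilde o$ are within $C$ of two vertices of the axis of $w$ in $\tilde G$. By (G1) and (G3), these vertices are at distance at most
$$C|w|+2C\le(C^2+2C)|\gamma'|.$$
The segment between them is thus covered by $C^2+2C$ fundamental domains of $w$. The image of each in $T_d$ has $\mu\le M$. The triangle inequality gives (2).

**Step 3. Proof of (1) when $d$ is odd.** Fix an integer $m>\max\{M_1,2C+2\}$. We claim that an $(m,d)$-move takes a word representing a variant of $\gamma$ to another such word.

Let $w=u^mz$ be cyclically reduced and represent a variant $\gamma'$. If $u$ were hyperbolic on $T_d$, we would have $\mu(o,u^mo)\ge m$, contrary to (2). So $u$ is not hyperbolic on $T_d$.

Let $\ell\ge1$ be the translation length of $u$ in $\tilde G$. The word $u^m$ is cyclically reduced. By (G3), each of $\tilde o$ and $u^m\tilde o$ is within $C$ of both the axis of $u$ and the axis of $w$. These axes therefore share a segment of length at least $m\ell-2C\ge2\ell$.

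Suppose that the axis of $u$ has a red edge. Then the common segment contains coherently oriented red edges $\tilde e$ and $u\tilde e$. The axis of $w$ projects to $T_d$ without backtracking, so their images are distinct and coherently oriented. This makes $u$ hyperbolic on $T_d$, a contradiction.

So the axis of $u$ is yellow, and it meets the axis of $w$ at a vertex $y$. The path $[y,u^{-d}y]$ followed by $u^{-d}[y,wy]$ projects to $\gamma'$ with the $d$-th power of a yellow loop inserted into one syllable. Reducing that syllable gives a variant representing $u^{-d}w$. This proves the claim.

By Proposition 2.1, for large $d$ a shortest word conjugate to $h(\gamma)$ modulo $F^d$ represents a variant of $\gamma$. Step 1 now gives
$$L_n(\gamma)\ge L_d(\gamma)\ge L(\gamma)-\mathcal E(\gamma).$$

**Step 4. Proof of (1) when $d$ is a power of two and $d^3\mid n$.** Let $w$ be a cyclically reduced word representing $\gamma$. Its image in $Q=Q_d$ is hyperbolic. The centralizer of this image acts on its axis by translations. This action is faithful because edge stabilizers are trivial. So the centralizer is an infinite cyclic group $\langle c\rangle$, and we may write $w=c^\nu$ in $Q$ with
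$$1\le\nu\le\mu_d(\gamma)\le M.$$

We first show that the stable length of $w$ in $Q$ satisfies
$$\tau(w)\ge L(\gamma)-\mathcal E(\gamma).\tag{3}$$
Given $j\ge1$, choose a circuit $\sigma$ conjugate to $w^j$ in $Q$ with $L(\sigma)$ minimal. It has a red edge, since $w^j$ is hyperbolic.

Suppose that $\sigma$ is not $d$-reduced. Then $\sigma=a\beta$, where $a$ is a non-trivial closed syllable with label in $N_d$. The closed path $\beta$ represents the same conjugacy class in $Q$. By (G2), $L(\beta)\le L(\sigma)-\rho(d)+C$, which contradicts minimality for large $d$.

So $\sigma$ is $d$-reduced, and hence is a variant of $\gamma^j$. Step 1 applied to $\gamma^j$ gives
$$|w^j|_Q\ge L(\sigma)\ge j\big(L(\gamma)-\mathcal E(\gamma)\big).$$
This proves (3).

Next we check the hypotheses of Lemma 2.3 with $p=d$ and $q=d^2$. We may assume $d\ge2M$. Let $x,y$ be prefixes of $w$ such that $z=[xy^{-1},w]$ lies in $F^{d^2}$. The element $z$ is a product of six prefixes of $w$ or their inverses. So (2) gives $\mu(o,zo)\le6M_1$.

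The image of $z$ in $Q$ is a product of $d$-th powers of elements of $K_d$, and $K_d$ acts freely on $T_d$. Suppose that this image is non-trivial. Then $[o,zo]$ projects to a nonempty reduced loop in the graph $K_d\backslash T_d$. Read this loop as a word in the free group on the edges of that graph. It is a product of $d$-th powers.

Fix an integer $m>6M_1$. For large $d$, Theorem 2.2 shows that this word contains an $m$-th power. The repeated subword is a cyclically reduced loop. So $[o,zo]$ contains $m$ consecutive fundamental domains of the axis of an element of $K_d$. This gives $\mu(o,zo)\ge m$, a contradiction.

Hence $z=1$ in $Q$, and the image of $xy^{-1}$ lies in $\langle c\rangle$. Lemma 2.3 and (3) give
$$L_n(\gamma)\ge\|w\|_{d^3}\ge\nu\lfloor\tau(c)\rfloor\ge\tau(w)-\nu\ge L(\gamma)-\mathcal E(\gamma)-M.$$
This completes the proof for circuits.

**Step 5. Paths.** Let $\gamma$ be a path. Add to $G$ a red edge $t$ from the terminal vertex of $\gamma$ to its initial vertex, labelled by a new free generator. Only finitely many labelled graphs arise in this way.

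Since $F$ is a retract of $F*\langle t\rangle$, the circuit $\gamma t$ is $d$-reduced. It has the same syllables as $\gamma$, with the same defects. The old tree $T_d$ embeds in the new one, and any element taking an edge of the old tree into the old tree belongs to $Q_d$. So the axis of an element outside $Q_d$ meets the old tree in at most one translation length. It follows that $\mu_d(\gamma t)\le2M+1$.

Finally, $L(\gamma t)=L(\gamma)+1$ and $L_n(\gamma t)\le L_n(\gamma)+1$. So $D_n(\gamma)\le D_n(\gamma t)$. Since $|\gamma t|\le2|\gamma|$, the circuit case with constants $2M+1$ and $\varepsilon/2$ finishes the proof. ∎

## 4. Train tracks

Every element of $\mathrm{Out}(F)$ has a positive power represented by a completely split relative train track map [9, Theorem 4.28 and Lemma 4.42]. Fix such a map $f:G\to G$, with invariant filtration $\emptyset=G_0\subset\dots\subset G_J=G$ and strata $H_s$. Take $h$ to be a homotopy inverse of the marking.

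The *height* of a path or circuit is the least $s$ such that $G_s$ contains all its edges. Write $f_\#(\gamma)$ for the reduction of $f(\gamma)$. A decomposition of $\gamma$ into subpaths is a *splitting* if, for every $k$, there is no cancellation between their $f^k_\#$-images. We use the following standard properties; see [1, §5] and [9, §4].

* **(T1)** Each stratum is of one of three kinds.
  * A *zero stratum* satisfies $f(H_s)\subset G_{s-1}$.
  * An *NEG stratum* is a single edge $E$ with $f(E)=Eu$. Here either $u$ is trivial, or $u$ is a closed path in $G_{s-1}$ and this decomposition is a splitting.
  * An *EG stratum* has an irreducible transition matrix with Perron–Frobenius eigenvalue $\lambda>1$. For each edge $e$ of $H_s$, the path $f(e)$ begins and ends with edges of $H_s$. The decomposition of $f^k_\#(e)$ into single edges of $H_s$ and maximal subpaths in $G_{s-1}$ is a splitting.
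* **(T2)** Every path or circuit has an iterate that is trivial or *completely split*. The latter means that it has a splitting whose terms are single edges, indivisible Nielsen paths, exceptional paths, and paths in zero strata.
* **(T3)** If $H_s$ is EG, a term of height $s$ is either an edge of $H_s$, or a path fixed by $f_\#$ that begins and ends with edges of $H_s$. If $H_s=\{E\}$ is NEG and $f_\#(u)\ne u$, the only terms of height $s$ are $E$ and $\bar E$.
* **(T4)** The conjugacy classes of the fundamental groups of the non-contractible components of $G_s$ are permuted by the outer automorphism that $f$ represents.

When working at height $s$, we take $Y$ to be $G_{s-1}$ together with all the vertices. We write $\gamma_k=f^k_\#(\gamma)$.

**Lemma 4.1.** *Let $H_s$ be an EG stratum with eigenvalue $\lambda$, and let $\gamma$ be a completely split path or circuit of height $s$.*

*(a) There is a finite set $\mathcal P$ of paths in $G_{s-1}$ such that each non-trivial syllable $a$ of each $\gamma_k$ has the form $f_\#^{j(a)}(\beta)$ with $\beta\in\mathcal P$. The exponents can be chosen so that, for each $1<\theta<\lambda$,*
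$$\sum_a\theta^{j(a)}\le C_\theta\big(|\gamma_k|+\theta^k\big),$$
*where the sum is over the non-trivial syllables of $\gamma_k$ and $C_\theta$ is independent of $k$.*

*(b) There is $d_0$ such that $\gamma_k$ is $d$-reduced for all $d\ge d_0$ and all $k$.*

*(c) After increasing $d_0$, there is $M$ such that $\mu_d(\gamma_k)\le M$ for all $d\ge d_0$ and all $k$.*

*Proof.* Group consecutive terms of height less than $s$. By (T3), this splits $\gamma$ into edges of $H_s$, fixed paths that begin and end with red edges, and syllables.

(a) Let $\mathcal P$ consist of the non-trivial syllables of $\gamma$ and of the paths $f(e)$, for all oriented edges $e$ of $H_s$. The fixed paths and the syllables in our splitting contribute boundedly many syllables to $\gamma_k$, with $j=0$ and $j=k$ respectively.

Consider a term that is an edge $e$ of $H_s$. The number of red edges in $f_\#^i(e)$ is within a bounded ratio of $\lambda^i$. By (T1), each non-trivial syllable of $f^k_\#(e)$ arises as the $f_\#^j$-image of a syllable of $f(e')$, where $0\le j<k$ and $e'$ is an occurrence of a red edge in $f_\#^{k-j-1}(e)$. These syllables therefore contribute
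$$O\Big(\sum_{j<k}\lambda^{k-j}\theta^j\Big)=O(\lambda^k)=O(|\gamma_k|).$$

(b) Suppose that $\gamma_k$ contains $e\,a\,\bar e$, with $e$ red and $a$ yellow. Then $a=f^j_\#(\beta)$ is a non-trivial loop, with $\beta\in\mathcal P$. Let $j_0\le j$ be least such that $f^{j_0}_\#(\beta)$ is closed. This loop is non-trivial and depends only on $\beta$.

By Lemma 2.4, for large $d$ none of these finitely many loops has its label in $F^d$. The element $h(a)$ is the image of one of these labels under an automorphism of $F$. Hence $h(a)\notin F^d$.

(c) Fixed paths have bounded length, and syllables project to points of $T_d$. By the triangle inequality for $\mu$, it therefore suffices to treat the case where $\gamma$ is a single edge $e$ of $H_s$. By (b), we may assume that all the paths $f^k_\#(e)$ are $d$-reduced.

For this proof, change the edge lengths of $T$ and $T_d$. Give the edges of $H_s$ their Perron–Frobenius lengths, scaled to be at least $1$. Give the other red edges length $1$. We will bound the number of fundamental domains of an axis that a lift of $f^k_\#(e)$ can contain. Up to rounding, this number does not depend on the edge lengths.

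A lift of $f$ induces a map $f_T:T\to T$, which we take to be linear on edges. It satisfies $f_T(gx)=\alpha(g)f_T(x)$ for some $\alpha\in\mathrm{Aut}(F)$. By (T4), $\alpha$ permutes the non-trivial vertex stabilizers. Hence $\alpha(N_d)=N_d$.

For the same reason, there is a continuous map $f'_T:T\to T$ with $f'_T(gx)=\alpha^{-1}(g)f'_T(x)$. To construct it, define it on representatives of the vertex orbits, extend equivariantly, and extend linearly over edges. The composite $f'_Tf_T$ is $F$-equivariant and $F\backslash T$ is compact. So this composite moves every point by at most some constant $B/2>0$.

Both maps descend to $T_d$, where the same bound holds. Thus the induced map $f_d:T_d\to T_d$ satisfies
$$f_d(x)=f_d(y)\ \Longrightarrow\ \operatorname{dist}(x,y)\le B,\tag{4}$$
with $B$ independent of $d$.

Let $\sigma_0$ parametrize a lift of $e$ in $T_d$ by arc length, and put $\sigma_k(x)=f_d^k\big(\sigma_0(x/\lambda^k)\big)$. By (T1) and (b), $\sigma_k$ is the arc-length parametrization of a segment that lifts $f^k_\#(e)$. In particular, $f_d$ is injective on the image of each $\sigma_k$.

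Say that $(\ell,t)$, with $\ell,t>0$, is a *repetition at level $k$* if there are an interval $I$ of length $\ell$ and an element $u\in Q_d$ with
$$u\sigma_k(x)=\sigma_k(x+t)\qquad\text{for all }x\in I.$$
Such a $u$ is hyperbolic with translation length $t$, so $t\ge1$. There is no repetition at level $0$, because edge stabilizers are trivial.

We claim that if $(\ell,t)$ is a repetition at level $k\ge1$ and $\ell>2B\lambda$, then
$$(\ell/\lambda-2B,\ t/\lambda)$$
is a repetition at level $k-1$.

Put $u'=\alpha^{-1}(u)$. For $x\in I/\lambda$, the points $u'\sigma_{k-1}(x)$ and $\sigma_{k-1}(x+t/\lambda)$ have the same image under $f_d$. By (4), both ends of the segment $u'\sigma_{k-1}(I/\lambda)$ are within $B$ of the image of $\sigma_{k-1}$. Remove length $B$ from each end of this segment. Since $T_d$ is a tree, what remains lies in the image of $\sigma_{k-1}$. As $f_d$ is injective there, we get $u'\sigma_{k-1}(x)=\sigma_{k-1}(x+t/\lambda)$ on the shortened interval. This proves the claim.

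Put $B'=2B\lambda/(\lambda-1)$. The operation in the claim leaves $(\ell+B')/t$ unchanged. Since level $0$ has no repetition, iterating it leads to a repetition with $\ell\le2B\lambda$ and $t\ge1$. So every repetition satisfies $\ell/t\le2B\lambda+B'$.

Finally, suppose that an axis with translation length $t$ meets the image of $\sigma_k$ in a segment of length $\ell+t>t$. Then $(\ell,t)$ is a repetition. So this segment is at most $1+2B\lambda+B'$ translation lengths long, which proves (c). ∎

**Proposition 4.2.** *Let $\gamma$ be a path or circuit in $G$, and let $\theta>1$ and $\varepsilon>0$. For all sufficiently large $n$,*
$$D_n(\gamma_k)\le\varepsilon\big(|\gamma_k|+\theta^k\big)\qquad\text{for all }k\ge0.$$

*Proof.* We induct on the height $s$ of $\gamma$. Trivial paths have defect $0$.

By Lemma 2.4, any fixed finite set of values of $k$ can be ignored. In particular, we may replace $\gamma$ by an iterate. If some iterate has height less than $s$, we are done by induction; this covers zero strata. By (T2), we may therefore assume that $\gamma$ is completely split of height $s$, and that $H_s$ is EG or NEG.

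Put $X_k=|\gamma_k|+\theta^k$, and let $0<\eta\le1$. We show that for large $n$, the defect $D_n(\gamma_k)$ is at most $\eta X_k$ times a constant independent of $\eta$, $k$ and $n$. Throughout, $d=d(n)$, which tends to infinity with $n$.

**The EG case.** Decreasing $\theta$ only strengthens the claim, so assume $\theta<\lambda$. By Lemma 4.1(b) and (c), Proposition 3.1 applies to all the $\gamma_k$ with a single constant $M$. Apply the induction hypothesis to the finitely many paths in $\mathcal P$, and use Lemma 4.1(a). For large $n$ and all $k$, we obtain
$$D_n(\gamma_k)\le\eta|\gamma_k|+\sum_aD_d(a)\le\eta|\gamma_k|+\eta\sum_a\big(|a|+\theta^{j(a)}\big)\le(2+C_\theta)\,\eta X_k .$$
Here $a$ runs over the non-trivial syllables of $\gamma_k$.

**The NEG case.** Write $f(E)=Eu$. By (T1),
$$f^k_\#(E)=ER_k,\qquad R_k=u\,f_\#(u)\cdots f_\#^{k-1}(u),$$
with no cancellation. Let $p$ be the number of red edges of $\gamma$.

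For a syllable $a$ of $\gamma$, put $\iota=1$ if $a$ is preceded by $E$, and $\iota=0$ otherwise. Put $\iota'=1$ if $a$ is followed by $\bar E$, and $\iota'=0$ otherwise. Let $a^{(k)}$ be the reduction of
$$R_k^{\iota}\,f^k(a)\,\bar R_k^{\iota'}.$$
Replacing each syllable $a$ of $\gamma$ by $a^{(k)}$ gives an edge path homotopic to $f^k(\gamma)$.

If $a$ lies between a red edge and its inverse, then $a$ is a non-trivial loop and $\iota=\iota'$. In that case $h(a^{(k)})$ is the image of $h(a)$ under an automorphism of $F$. So for large $d$, it lies outside $F^d$ for every $k$. Hence the edge path just described is reduced, equals $\gamma_k$, and is $d$-reduced.

Since $\gamma_k$ has $p$ red edges, $\mu_d(\gamma_k)\le p$. For large $n$ and all $k$, Proposition 3.1 gives
$$D_n(\gamma_k)\le\eta|\gamma_k|+\sum_aD_d\big(a^{(k)}\big).\tag{5}$$
The sum is over the at most $p+1$ syllables of $\gamma$.

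We claim that there is $j$, depending on $\eta$ but not on $n$, such that
$$|R_{k-j}|\le\eta X_k\qquad\text{for all }k\ge j.\tag{6}$$
This is clear if $u$ is trivial. Otherwise $u$ is a loop at a vertex fixed by $f$. By Levitt's theorem, $|f^i_\#(u)|$ is within a bounded ratio of some $(i+1)^\delta\lambda^i$.

* If $\lambda=1$, then $|R_i|=O(\theta^i)$. So $|R_{k-j}|=O(\theta^{-j}X_k)$.
* If $\lambda>1$, then $|R_i|$ is within a bounded ratio of $i^\delta\lambda^i$ for $i\ge1$. So $|R_{k-j}|=O(\lambda^{-j}|R_k|)$. By (T3), $E$ or $\bar E$ is a term of the splitting of $\gamma$. Hence $|R_k|\le|\gamma_k|\le X_k$.

The implied constants are independent of $j$ and $k$, so (6) holds for large $j$.

Fix such a $j$, and let $k\ge j$. For a syllable $a$ of $\gamma$, put $b=f_\#^{k-j}(a^{(j)})$. Since $R_k=R_{k-j}\,f^{k-j}_\#(R_j)$, the path $a^{(k)}$ is the reduction of $R_{k-j}^\iota\,b\,\bar R_{k-j}^{\iota'}$. The triangle inequalities for $|\cdot|$, $L$ and $L_d$, together with (G1) and (6), give
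$$|b|\le|\gamma_k|+2\eta X_k,\qquad D_d\big(a^{(k)}\big)\le D_d(b)+4C\eta X_k .$$
The finitely many paths $a^{(j)}$ have height less than $s$. By induction, for large $n$ and all $k\ge j$,
$$D_d(b)\le\eta\big(|b|+\theta^{k-j}\big)\le3\eta X_k.$$
Substituting in (5) gives
$$D_n(\gamma_k)\le\big(1+(p+1)(3+4C)\big)\,\eta X_k\qquad(k\ge j).$$
The finitely many $k<j$ are covered by Lemma 2.4. ∎

## 5. Proofs of the main results

*Proof of Theorem A.* The upper bound is immediate. Choose $f:G\to G$ as in Section 4, representing the outer class of $\varphi^q$ for some $q\ge1$. For $0\le i<q$, let $\gamma$ be the circuit representing $\varphi^i(g)$. Then
$$L(\gamma_k)=\|\varphi^{qk+i}(g)\|,\qquad L_n(\gamma_k)=\|\varphi^{qk+i}(g)\|_n.$$
By exponential growth and (G1), there are $\theta>1$ and $C'$ such that $|\gamma_k|+\theta^k\le C'L(\gamma_k)$ for all $k$. Apply Proposition 4.2 with $\varepsilon/C'$. It gives $D_n(\gamma_k)\le\varepsilon L(\gamma_k)$ for all large $n$ and all $k$. There are only finitely many $i$, so this proves the statement for conjugacy classes.

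For elements, extend $\varphi$ to $F*\langle t\rangle$ by fixing $t$. Then
$$\|\varphi^k(gt)\|=|\varphi^k(g)|+1,\qquad\|\varphi^k(gt)\|_n\le|\varphi^k(g)|_n+1.$$
Apply the first statement to $gt$ with $\varepsilon/2$. For large $n$ and all $k$, we get
$$|\varphi^k(g)|-|\varphi^k(g)|_n\le\tfrac\varepsilon2\big(|\varphi^k(g)|+1\big)\le\varepsilon|\varphi^k(g)|.\qquad∎$$

*Proof of Corollary B.* Choose one conjugacy class for each of the finitely many exponential growth types of $\Phi$. Apply Theorem A to each with $\varepsilon=1/2$, and take $n_0\ge2$ large enough for all of them. This proves part 1.

For $n\ge2$ we have $\mathrm{EGR}(\Phi_n)\ge1$. Together with part 1, this gives $\mathrm{EGR}(\Phi_n)\ge\mathrm{EGR}(\Phi)$. The reverse inequality holds because $\|\cdot\|_n\le\|\cdot\|$. This proves part 2.

For part 3, there are a class $g$ and constants $c>0$ and $\lambda>1$ such that $\|\Phi^k(g)\|_n\ge c\lambda^k$ for all $k\ge0$. So $\Phi_n$ has infinite order. Let $H\le\mathrm{Out}(B_r(n))$ contain $\Phi_n$ and have a finite symmetric generating set. Each generator multiplies conjugacy lengths by at most some common constant $K>1$. Hence
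$$c\lambda^k\le K^{|\Phi_n^k|_H}\,\|g\|_n ,$$
so the word length $|\Phi_n^k|_H$ grows linearly in $k$. ∎

*Proof of Corollary C.* Theorem A gives $1\Rightarrow3$, and $3\Rightarrow2$ is clear.

Suppose that $g$ grows polynomially. By [12, Proposition 1.4], it has a representative in a finitely generated subgroup $P$ with the following property. Some representative $\alpha$ of a positive power of $\Phi$ preserves $P$, and $\alpha|_P$ grows polynomially. By [4, Theorem 1.6], $\alpha|_P$ induces an element of finite order in $\mathrm{Out}(P/P^n)$ for every $n$. Since $P^n\subset F^n$, the image of the class $g$ has a finite $\Phi_n$-orbit for every $n$. This proves $2\Rightarrow1$. ∎
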